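\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\newtheorem*{teo*}{Theorem}
\newtheorem*{conj*}{Conjecture}
\newtheorem*{definition*}{Definition}
\newtheorem*{notA}{Notation A}

\DeclareMathOperator{\Isom}{Isom}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\OO}{\mathrm{O}}
\newcommand{\PL}{\mathrm{PL}}
\newcommand{\TOP}{\mathrm{TOP}}
\newcommand{\GG}{\mathrm{G}}
\newcommand{\wt}{\widetilde}

\title[The magic number conjecture]{A counterexample to the magic number conjecture of Farb and Weinberger}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a closed aspherical Riemannian manifold. Farb and Weinberger proved that if $\pi_1(M)$ has infinite index in the isometry group of the universal cover, then $M$ is an orbibundle with locally homogeneous fibres. They conjectured that it suffices for the index to exceed a constant depending only on $\pi_1(M)$. We disprove this in every dimension $n\ge 30$. Our manifolds carry metrics of arbitrarily large finite index, and no smooth closed aspherical manifold with commensurable fundamental group is such an orbibundle. The fundamental groups of the examples have infinite centre.
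\end{abstract}

\maketitle

\section{Introduction}

The following theorem of B. Farb and S. Weinberger \cite[Theorem 1.2]{FW} describes the aspherical manifolds whose universal cover has continuous symmetry.

\begin{teo*}[Farb--Weinberger]
Let $M$ be a closed aspherical Riemannian manifold. If $\Isom(\wt M)$ is not discrete, then $M$ is a Riemannian orbibundle over a good orbifold, and its fibres are closed, aspherical, locally homogeneous manifolds of positive dimension.
\end{teo*}

An orbibundle is a map locally modelled on $(V\times F)/D\to V/D$, with $D$ a finite group. An orbifold is good if it is covered by a manifold. The base is allowed to be a point. We call a smooth closed aspherical manifold a \emph{homogeneous orbibundle} if it satisfies the conclusion of the theorem for some metric.

For a metric $g$ on $M$ we write
$$
i(M,g)=[\Isom(\wt M,\wt g):\pi_1(M)].
$$
This index is finite exactly when $\Isom(\wt M,\wt g)$ is discrete. Farb and Weinberger proposed that a sufficiently large finite amount of symmetry should have the same effect as an infinite amount \cite[Conjecture 1.6]{FW}.

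\begin{conj*}[Farb--Weinberger]
In the theorem above, the hypothesis $i(M,g)=\infty$ can be replaced by $i(M,g)>C$, where $C$ depends only on $\pi_1(M)$.
\end{conj*}

Such a constant is known as a magic number. The purpose of this paper is to show that it need not exist. We first recall what is known, and what a counterexample ought to do.

Farb and Weinberger found a magic number for manifolds which admit a locally symmetric metric of noncompact type \cite{FW}. G. Avramidi \cite{Av} studied the corresponding problem for noncompact locally symmetric manifolds of finite volume. W. van Limbeek \cite{vL} proved the conjecture with a constant which also depends on bounds for the Ricci curvature, the diameter and the injectivity radius.

A metric which is invariant under a finite group can be perturbed equivariantly, so the conjecture has to be understood as a statement about the manifold and not about the given metric. It is also reasonable to allow finite covers. Indeed, S. Cappell, S. Weinberger and M. Yan \cite{CWY} constructed closed aspherical topological manifolds which have no circle action although their fundamental groups have nontrivial centre, and I. Mundet i Riera \cite{Mu} showed that these manifolds admit actions of all cyclic groups of odd order. Their double covers, however, are homotopy equivalent to products with a circle. Finally, since $C$ is to depend only on $\pi_1(M)$, one may wish to allow a change of smooth structure.

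We show that the conjecture fails even after all these allowances. To do so, we isolate a consequence of its conclusion which involves only the fundamental group.

\begin{definition*}
A torsion-free group $\pi$ is \emph{of Seifert type} if it has a nontrivial normal subgroup $\Lambda$ such that
\begin{enumerate}
\item $\Lambda$ is isomorphic to a cocompact lattice in a Lie group with finitely many components, and
\item $\pi/\Lambda$ acts smoothly, properly and cocompactly on a contractible manifold without boundary.
\end{enumerate}
\end{definition*}

The action in (2) need not be effective, and the manifold may be a point. The fundamental group of a homogeneous orbibundle is of Seifert type (Lemma \ref{le:orbibundle}). Two groups are \emph{commensurable} if they have isomorphic subgroups of finite index. We denote by $\mu$ the discrete group of all complex roots of unity of order prime to $3$.

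We prove the following (Theorem \ref{te:main}).

\begin{teo*}
Let $k\ge1$ and $n\ge 30k$. There exists a smooth closed aspherical $n$-manifold $M$ such that $\mu^k$ acts smoothly and freely on $M$, and no torsion-free group commensurable with $\pi_1(M)$ is of Seifert type.
\end{teo*}

\begin{cor}\label{co:magic}
For every $n\ge30$ there exists a smooth closed aspherical $n$-manifold $M$ with the following properties.
\begin{enumerate}
\item For every $C$ there is a metric $g$ on $M$ with $C<i(M,g)<\infty$.
\item Let $M'$ be a smooth closed aspherical manifold whose fundamental group is commensurable with that of $M$. Then $M'$ is not a homogeneous orbibundle, and $\Isom(\wt{M'})$ is discrete for every metric on $M'$.
\end{enumerate}
In particular, the conjecture of Farb and Weinberger is false.
\end{cor}

\begin{proof}
Take $M$ as in the theorem, with $k=1$. By Lemma \ref{le:orbibundle}, $M'$ is not a homogeneous orbibundle, and the theorem of Farb and Weinberger gives the rest of (2). Let $r>C$ be a positive integer prime to $3$, and choose a metric $g$ invariant under the subgroup of $\mu$ of order $r$. The lifts to $\wt M$ of the elements of this subgroup form a group of isometries containing $\pi_1(M)$ with index $r$. Hence $i(M,g)\ge r$, and $i(M,g)$ is finite by (2).
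\end{proof}

Two variants of the conjecture are not settled by these examples. The centre of $\pi_1(M)$ is $\ZZ^k$, so we say nothing about the important case in which $\pi_1(M)$ has no nontrivial normal abelian subgroup. Also, as a topological manifold, $M$ is a principal torus bundle. Thus we do not refute the statement obtained by allowing topological orbibundles with a non-smoothable base.

The construction is as follows. We build an aspherical manifold $N$ whose Spivak fibration does not come from a vector bundle, because of an obstruction of order $3$. This use of the reflection group trick is due to M. Davis and J.-C. Hausmann \cite{DH}. We add two features. First, the obstruction is carried by a subcomplex whose fundamental group has no nontrivial finite quotient, so it survives in every finite cover of $N$. Second, there is a class $e\in H^2(N;\ZZ)$ such that the circle bundle with Euler class $re$ is smoothable whenever $r$ is prime to $3$. So the quotients of one circle bundle by arbitrarily large finite subgroups of the circle are smoothable, while its quotient by the whole circle is not, even virtually and up to homotopy.

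Section \ref{sec:preliminary} collects the group theory and the homotopy theory that we need, and Section \ref{sec:results} contains the construction. Since the question comes from Riemannian geometry and the methods do not, we state explicitly the facts from geometric topology on which we rely. A general reference for them is \cite{MM}.

\section{Preliminary lemmas}\label{sec:preliminary}

All closed manifolds are assumed to be connected.

\begin{lem}\label{le:orbibundle}
The fundamental group of a homogeneous orbibundle is of Seifert type. A subgroup of finite index in a group of Seifert type is of Seifert type.
\end{lem}

\begin{proof}
Let $M\to B$ be a homogeneous orbibundle with generic fibre $F$. Write $B=\wt B/\Delta$, where $\wt B$ is a simply connected smooth manifold and $\Delta$ acts smoothly, properly and cocompactly. The pullback of the orbibundle to $\wt B$ is a fibre bundle $F\to E\to\wt B$, and $E$ is a regular cover of $M$ with deck group $\Delta$.

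Since $F$ and $E$ are aspherical, $\wt B$ is a $K(A,2)$, where $A$ is the kernel of $\pi_1(F)\to\pi_1(E)$. The group $A$ is torsion-free. If it were nontrivial, $\wt B$ would have nonzero rational homology in every even degree. Hence $A=0$, the manifold $\wt B$ is contractible, and $\Lambda=\pi_1(F)$ is a normal subgroup of $\pi_1(M)$ with quotient $\Delta$. It is nontrivial because $\dim F>0$.

The universal cover $\wt F$ is homogeneous \cite{Si}. Thus the Lie group $\Isom(\wt F)$ acts transitively on a connected manifold with compact stabilizers, so it has finitely many components. It contains $\Lambda$ as a cocompact lattice. This proves the first statement.

For the second, let $\pi'\le\pi$ have finite index and let $\Lambda$ be as in the definition. Then $\Lambda$ is infinite, so $\Lambda\cap\pi'$ is nontrivial, and it has properties (1) and (2) in $\pi'$.
\end{proof}

\begin{lem}\label{le:smith}
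Let a discrete group $\Delta$ act smoothly, properly and cocompactly on a contractible manifold $V$ without boundary. Then every finite central subgroup of $\Delta$ acts trivially on $V$.
\end{lem}

\begin{proof}
Otherwise some central element acts as a diffeomorphism of prime order $p$. Its fixed set $V_0$ is a $\Delta$-invariant submanifold, closed in $V$ and of smaller dimension. By Smith theory, $V_0$ is $\FF_p$-acyclic \cite[Chapter III]{Bre}. Thus $V$ and $V_0$ are both $\FF_p$-acyclic $\Delta$-complexes with finite stabilizers and compact quotient. The compactly supported cohomology of any such complex is $H^*(\Delta;\FF_p\Delta)$; see \cite[\S VIII.7]{Bro}. But in degree $\dim V$ this cohomology is nonzero for $V$ and zero for $V_0$, a contradiction.
\end{proof}

\begin{lem}\label{le:lattice}
Let $R$ be a finitely generated subgroup of a group $\pi$, and suppose that $R$ has no nontrivial finite quotient. Let $\Lambda$ be a normal subgroup of $\pi$ which is isomorphic to a cocompact lattice in a Lie group with finitely many components. Then $R$ centralizes $\Lambda$.
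\end{lem}

\begin{proof}
Regard $\Lambda$ as such a lattice in a Lie group with identity component $L$. Then $\Lambda$ and its finite index subgroup $\Lambda\cap L$ are finitely generated. Let $\Lambda_0$ be the intersection of all the subgroups of finite index in $\Lambda$. By Malcev's theorem, the image of $\Lambda\cap L$ under the adjoint representation is residually finite. Hence $\Lambda_0$ is a discrete subgroup of the centre of $L$, and so it is a finitely generated abelian group.

The subgroup $\Lambda_0$ is characteristic in $\Lambda$, and both $\Lambda_0$ and $\Lambda/\Lambda_0$ are finitely generated and residually finite. Their automorphism groups are therefore residually finite \cite{Ba}. It follows that $R$ acts trivially on $\Lambda_0$ and on $\Lambda/\Lambda_0$. The automorphisms of $\Lambda$ with these two properties form an abelian group. Since $R$ is finitely generated and has no nontrivial finite quotient, it is perfect. Hence it acts trivially on $\Lambda$.
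\end{proof}

Next we need an aspherical substitute for the $2$-sphere.

\begin{lem}\label{le:X}
There exist a finite aspherical $2$-complex $X$ and a map $u:X\to S^2$ such that $u$ is an isomorphism on integral homology, and $\pi_1(X)$ is infinite, has trivial centre, and has no nontrivial finite quotient.
\end{lem}

\begin{proof}
Higman's group
$$
H=\langle a_i,\ i\in\ZZ/4\mid a_i^{-1}a_{i+1}a_i=a_{i+1}^2\rangle
$$
is infinite and has no nontrivial finite quotient \cite{Hi}. Its presentation complex $Y$ is aspherical and acyclic \cite{DV}, and each $a_i$ has infinite order. Let $X$ be the union of two copies of $Y$ along the circle $a_0$.

This circle is $\pi_1$-injective in both copies, so $X$ is aspherical and $\pi_1(X)=H*_{\ZZ}H$. This group is generated by two copies of $H$, so it has no nontrivial finite quotient. By the Mayer--Vietoris sequence, $X$ has the homology of $S^2$. Since $\dim X=2$, a generator of $H^2(X;\ZZ)$ is induced by a map $u:X\to S^2$. Finally, $\chi(X)=2\ne0$, so the centre of $\pi_1(X)$ is trivial by Gottlieb's theorem \cite{Go}.
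\end{proof}

Recall the classifying spaces
$$
B\OO\to B\PL\to B\TOP\to B\GG
$$
for stable vector bundles, stable piecewise linear and topological microbundles, and stable spherical fibrations. They are infinite loop spaces under Whitney sum, and there is a fibration sequence of infinite loop spaces $B\OO\to B\GG\to B(\GG/\OO)$; see \cite{BV,MM}. We say that a stable microbundle is \emph{homotopy linear} if its image in $B(\GG/\OO)$ is null-homotopic, that is, if its spherical fibration comes from a vector bundle. This property is preserved by pullback.

We denote by $\tau_N$ the stable topological tangent microbundle of a manifold $N$. If $N$ is closed, the spherical fibration of $\tau_N$ is inverse to the Spivak fibration, which is a homotopy invariant \cite{Sp}. Hence $\tau_N$ is homotopy linear whenever $N$ is homotopy equivalent to a smooth closed manifold.

\begin{lem}\label{le:alpha}
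There exists $\alpha\in\pi_{14}(B\PL)$ of order $3$ whose image in $\pi_{14}(B(\GG/\OO))$ is nonzero.
\end{lem}

\begin{proof}
By Bott periodicity, $\pi_{12}(\OO)=\pi_{13}(\OO)=0$. Hence $\pi_{13}(\PL)$ is isomorphic to $\pi_{13}(\PL/\OO)$. This is the group of homotopy $13$-spheres, which has order $3$ \cite{KM}. The stable stem $\pi_{13}(\GG)$ also has order $3$. Since $\pi_{13}(\GG/\PL)=0$, the map $\pi_{13}(\PL)\to\pi_{13}(\GG)$ is surjective, and so bijective. The map $\pi_{13}(\GG)\to\pi_{13}(\GG/\OO)$ is injective because $\pi_{13}(\OO)=0$. Thus a generator $\alpha$ of $\pi_{14}(B\PL)=\pi_{13}(\PL)$ has the required property.
\end{proof}

Fix a base point $x_0\in X$, and take $u(x_0)$ as the base point of $S^2$. Set $K=X^7$ and define
$$
c:K\to S^{14},\qquad c(x_1,\dots,x_7)=u(x_1)\wedge\dots\wedge u(x_7).
$$
Let $\xi$ be the stable microbundle over $K$ classified by $\alpha\circ c$. Let $v:K\to S^2$ be given by $v(x_1,\dots,x_7)=u(x_1)$. The \emph{degree} of a map $f$ from a closed oriented surface to $X$ is the degree of $u\circ f$.

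The next two lemmas give the properties of $\xi$ on which the construction rests.

\begin{lem}\label{le:nonlinear}
Let $\Sigma$ be a closed oriented surface and let $f:\Sigma\to X$ have degree $d$ prime to $3$. Then the pullback of $\xi$ by $f\times\mathrm{id}:\Sigma\times X^6\to K$ is not homotopy linear.
\end{lem}

\begin{proof}
Let $w:\Sigma\to S^2$ have degree one, and let
$$
c'=w\wedge u\wedge\dots\wedge u:\Sigma\times X^6\to S^{14}.
$$
By Hopf's theorem, $u\circ f$ is homotopic to $w$ followed by a self-map of $S^2$ of degree $d$. So the pullback in question is classified by $(d\alpha)\circ c'$.

The map $c'$ has a right inverse in the stable homotopy category. Indeed, $u$ is a homology isomorphism and hence a stable equivalence; $w$ has a stable right inverse, because the attaching map of the top cell of $\Sigma$ is null-homotopic after suspension; and the map from a product to the smash product has a stable right inverse. Therefore $c'$ induces an injection in every reduced cohomology theory, and in particular on homotopy classes of maps to $B(\GG/\OO)$. By Lemma \ref{le:alpha}, the image of $d\alpha$ in $\pi_{14}(B(\GG/\OO))$ is nonzero, which proves the lemma.
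\end{proof}

For $r\ge1$ let $p_r:L_r\to S^2$ be the quotient of the Hopf bundle $S^3\to S^2$ by the subgroup of order $r$ of the circle. It is a principal circle bundle. Let $K_r\to K$ be its pullback by $v$.

\begin{lem}\label{le:trivial}
If $r$ is prime to $3$, then the pullback of $\xi$ to $K_r$ is stably trivial.
\end{lem}

\begin{proof}
The composition $K_r\to K\to S^{14}$ factors through
$$
p_r\wedge\mathrm{id}:L_r\wedge S^{12}\to S^2\wedge S^{12}.
$$
So it suffices to show that $\beta=\alpha\circ(p_r\wedge\mathrm{id})$ is null-homotopic.

Consider the group of stable homotopy classes of maps $L_r\to S^2$. In the Atiyah--Hirzebruch spectral sequence, the only terms which contribute to it are $H^2(L_r;\ZZ)=\ZZ/r$ and $H^3(L_r;\ZZ/2)=\ZZ/2$. Hence the stable class of $p_r$ is annihilated by $2r$.

Since $B\PL$ is an infinite loop space, $\beta$ can be computed as a composition of maps of spectra, and such composition is bilinear. Thus $\beta$ is annihilated by $2r$, and also by the order of $\alpha$, which is $3$. It follows that $\beta=0$.
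\end{proof}

We now realize $\xi$ on a closed aspherical manifold by Davis's reflection group trick, as in \cite{DH}. We write $Q=\pi_1(K)$.

\begin{lem}\label{le:davis}
For every $m\ge29$ there exist a closed aspherical topological $m$-manifold $N$ and maps $j:K\to N$ and $\rho:N\to K$ such that
\begin{enumerate}
\item $\rho\circ j$ is homotopic to the identity,
\item $\tau_N$ is stably isomorphic to $\rho^*\xi$, and
\item the centralizer of $j_*(Q)$ in $\pi_1(N)$ is trivial.
\end{enumerate}
\end{lem}

\begin{proof}
Since $m>2\dim K$, there is a compact piecewise linear $m$-manifold $W$ with boundary, and a homotopy equivalence $K\simeq W$ under which the stable tangent microbundle of $W$ corresponds to $\xi$ \cite[\S 5]{Wa}.

Choose a flag triangulation of $\partial W$, for instance a barycentric subdivision of a combinatorial one. Let $S$ be its set of vertices, and for $s\in S$ let $D_s\subset\partial W$ be the cell dual to $s$. These cells make $W$ a manifold with corners. Let $N$ be the quotient of $(\ZZ/2)^S\times W$ in which $(a,x)$ is identified with $(a+s,x)$ whenever $x\in D_s$. Then $N$ is a closed aspherical manifold \cite[\S 11.1]{Da}. The inclusion of $\{0\}\times W$ and the projection to $W$ give maps $j$ and $\rho$ satisfying (1).

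Order the set $S$. Then $N$ is obtained from $W$ by a sequence of doublings, one for each $s\in S$. At each step a compact piecewise linear manifold $W'$ is doubled along the preimage $F$ of $D_s$, which is a submanifold of codimension zero in $\partial W'$. Using a collar of $F$, we identify the double with
$$
(W'\times\{0,1\})\cup(F\times[0,1])\subset\partial(W'\times[0,1]),
$$
in such a way that the folding map is homotopic to the projection to $W'$. Hence the stable tangent microbundle of the double is the pullback of $\tau_{W'}$ by the folding map. By induction, (2) holds.

For (3) we recall the description of $\pi_1(N)$ in \cite[\S 11.1]{Da}. Lift the triangulation of $\partial W$ to the boundary of the universal cover of $W$. Let $\wt S$ be the set of vertices of the lifted triangulation, and let $\wt C$ be the associated right-angled Coxeter group, with generating set $\wt S$. The group $Q$ permutes $\wt S$ freely, and $\pi_1(N)$ is a subgroup of finite index of $\wt C\rtimes Q$ which contains the factor $Q=j_*(Q)$.

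Suppose that $\gamma q$ centralizes $Q$, where $\gamma\in\wt C$ and $q\in Q$. Then $q$ is central in $Q$, so $q=1$ by Lemma \ref{le:X}. The set of generators occurring in a reduced word for $\gamma$ depends only on $\gamma$, so it is a finite $Q$-invariant subset of $\wt S$. As $Q$ is infinite and acts freely, this set is empty. Hence $\gamma=1$.
\end{proof}

\begin{lem}\label{le:tangent}
Let $p:E\to N$ be a principal bundle over a closed topological manifold, whose structure group is a torus $T$. Then $\tau_E$ is stably isomorphic to $p^*\tau_N$.
\end{lem}

\begin{proof}
The two pullbacks of $E$ to $N\times N$ agree over the diagonal, and this identification extends to an isomorphism of principal bundles over a neighbourhood of the diagonal. We obtain $T$-equivariant maps $P_{x,y}:E_x\to E_y$, defined and continuous for $y$ near $x$, with $P_{x,x}$ the identity. For $z\in E$, $y$ near $p(z)$ and $t$ near $0$ in the Lie algebra of $T$, consider
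$$
(z,y,t)\mapsto\bigl(z,\ \exp(t)\cdot P_{p(z),y}(z)\bigr).
$$
This is an isomorphism from the sum of the pullback of the tangent microbundle of $N$ and a trivial bundle to the tangent microbundle of $E$.
\end{proof}

\section{Results}\label{sec:results}

The following notation is in force throughout this section.

\begin{notA}
We fix $k\ge1$ and integers $n_1,\dots,n_k\ge30$. For each $a\in\{1,\dots,k\}$, the manifold $N_a$ and the maps $j_a$, $\rho_a$ are given by Lemma \ref{le:davis} with $m=n_a-1$, and $E_a\to N_a$ is the pullback of the Hopf bundle by $v\circ\rho_a$. We set
$$
N=N_1\times\dots\times N_k,\qquad E=E_1\times\dots\times E_k,\qquad \pi=\pi_1(E),
$$
and we write $j:K^k\to N$ for the product of the maps $j_a$.
\end{notA}

Thus $E\to N$ is a principal $T^k$-bundle, where $T^k=\RR^k/\ZZ^k$. The manifold $E$ is closed and aspherical, and there is a central extension
$$
1\to\ZZ^k\to\pi\to\pi_1(N)\to1.
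$$

We use the following facts from smoothing theory \cite[Essays I, IV and V]{KS}. Let $V$ be a closed topological manifold of dimension at least $5$, and let $\mathcal S(V)$ be the set of concordance classes of smooth structures on $V$. Then $\mathcal S(V)$ is nonempty if $\tau_V$ lifts to $B\OO$. In that case it is in bijection with $[V,\TOP/\OO]$, which is finite because the homotopy groups of $\TOP/\OO$ are finite. Moreover, concordant smooth structures are related by a diffeomorphism which is topologically isotopic to the identity.

\begin{lem}\label{le:action}
The manifold $E$ has a smooth structure for which there is a smooth free action of $\mu^k$.
\end{lem}

\begin{proof}
Taking products, we may assume that $k=1$. For $i\ge1$ let $r_i$ be the largest divisor of $i!$ which is prime to $3$. Let $V_i$ be the quotient of $E$ by the subgroup of order $r_i$ of the circle. Then $V_1=E$, and since $r_i$ divides $r_{i+1}$ there are covering maps $q_i:V_i\to V_{i+1}$.

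The circle bundle $V_i\to N$ is the pullback of $K_{r_i}\to K$ by $\rho_1$. By Lemmas \ref{le:tangent} and \ref{le:davis}, $\tau_{V_i}$ is the pullback of $\xi$ by a map which factors through $K_{r_i}\to K$. By Lemma \ref{le:trivial}, it is stably trivial. Hence $\mathcal S(V_i)$ is finite and nonempty.

Pullback by the $q_i$ makes the sets $\mathcal S(V_i)$ an inverse system, and its limit is nonempty. Choose smooth structures on the $V_i$ which represent an element of the limit. Then each $q_i$ is homotopic to a smooth covering map $q_i':V_i\to V_{i+1}$.

The composition $q_{i-1}'\circ\dots\circ q_1':E\to V_i$ is a smooth covering homotopic to the quotient map. So it is regular, and its deck group $A_i$ is cyclic of order $r_i$. We have $A_i\subseteq A_{i+1}$ for all $i$. The union of the $A_i$ is isomorphic to $\mu$, and it acts smoothly and freely on $E$.
\end{proof}

\begin{lem}\label{le:normal}
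Let $\pi'$ be a subgroup of finite index of $\pi$. Then $\pi'$ contains the preimage $R$ of $j_*(Q^k)$ in $\pi$, and in particular it contains $\ZZ^k$. If a normal subgroup $\Lambda$ of $\pi'$ is isomorphic to a cocompact lattice in a Lie group with finitely many components, then $\Lambda\subseteq\ZZ^k$.
\end{lem}

\begin{proof}
The pullback of $E$ by $j$ is isomorphic to $K_1^k$, so $R\simeq\pi_1(K_1)^k$ is finitely generated. Now $K_1$ is the product of $X^6$ and the circle bundle over $X$ whose Euler class generates $H^2(X;\ZZ)$. By the Gysin sequence, $H_1(K_1;\ZZ)=0$, so $R$ is perfect.

Since $R/\ZZ^k\simeq Q^k$ has no nontrivial finite quotient, every finite quotient of $R$ is generated by the image of $\ZZ^k$. It is therefore abelian, and hence trivial. It follows that $R$ has no proper subgroup of finite index, so $R\subseteq\pi'$.

By Lemma \ref{le:lattice}, $\Lambda$ centralizes $R$. Hence the image of $\Lambda$ in $\pi_1(N)$ centralizes $j_*(Q^k)$. This image is trivial by Lemma \ref{le:davis}(3), so $\Lambda\subseteq\ZZ^k$.
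\end{proof}

\begin{lem}\label{le:quotient}
Let $\pi'$ be a subgroup of finite index of $\pi$, and let $A$ be a nonzero direct summand of $\ZZ^k$. Then $\pi'/A$ is torsion-free, and it is not the fundamental group of any smooth closed aspherical manifold.
\end{lem}

\begin{proof}
By Lemma \ref{le:normal}, $\pi'$ is the preimage of a subgroup of finite index of $\pi_1(N)$ which contains $j_*(Q^k)$. Let $N'\to N$ be the corresponding cover. Then $j$ lifts to a map $j':K^k\to N'$, and $\pi'$ is the fundamental group of the pullback $E'\to N'$ of $E$.

Let $T\subseteq T^k$ be the subtorus with fundamental group $A$, and set $B=E'/T$. Then $B\to N'$ is a principal $T^k/T$-bundle. So $B$ is a closed aspherical topological manifold with fundamental group $\pi'/A$, and in particular this group is torsion-free. Any aspherical manifold with the same fundamental group is homotopy equivalent to $B$. It is therefore enough to show that $\tau_B$ is not homotopy linear.

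Since $A$ is a nonzero direct summand, it contains a vector $d=(d_1,\dots,d_k)$ with some coordinate prime to $3$. After renumbering, we may assume that this coordinate is $d_1$. Every integral homology class of degree $2$ in a connected complex is represented by a closed oriented surface. Applying this to $H_2(X^k;\ZZ)=\ZZ^k$, we obtain a closed oriented surface $\Sigma$ and maps $f_a:\Sigma\to X$ of degree $d_a$, for $a=1,\dots,k$. Put $y_0=(x_0,\dots,x_0)\in X^6$, and define $\varphi:\Sigma\times X^6\to K^k$ by
$$
\varphi(s,y)=\bigl((f_1(s),y),\ (f_2(s),y_0),\ \dots,\ (f_k(s),y_0)\bigr).
$$

Let $\omega\in H^2(\Sigma\times X^6;\ZZ)$ be the pullback of the orientation class of $\Sigma$. The Euler class of the pullback of $E'$ by $j'\circ\varphi$ is, up to sign,
$$
\omega\otimes d\in H^2(\Sigma\times X^6;\ZZ^k).
$$
Since $d\in A$, its image in $H^2(\Sigma\times X^6;\ZZ^k/A)$ is zero. Hence the pullback of the bundle $B\to N'$ is trivial, and $j'\circ\varphi$ lifts to a map $\psi:\Sigma\times X^6\to B$.

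By Lemmas \ref{le:tangent} and \ref{le:davis}, $\psi^*\tau_B$ is the sum of the pullbacks of $\xi$ by the $k$ components of $\varphi$. The map $c$ is constant on $X\times\{y_0\}$, so all these pullbacks except the first are trivial. The first is not homotopy linear, by Lemma \ref{le:nonlinear}. Hence $\tau_B$ is not homotopy linear.
\end{proof}

\begin{teo}\label{te:main}
Let $k\ge1$ and $n\ge30k$. There exists a smooth closed aspherical $n$-manifold $M$ such that $\mu^k$ acts smoothly and freely on $M$, and no torsion-free group commensurable with $\pi_1(M)$ is of Seifert type.
\end{teo}

\begin{proof}
In Notation A, choose the $n_a$ so that $n_1+\dots+n_k=n$. Let $M$ be the manifold $E$, with the smooth structure and the action given by Lemma \ref{le:action}.

Suppose that some torsion-free group commensurable with $\pi$ is of Seifert type. By Lemma \ref{le:orbibundle}, some subgroup $\pi'$ of finite index in $\pi$ is of Seifert type. Let $\Lambda$ be a normal subgroup of $\pi'$ as in the definition, and let $V$ be a contractible manifold on which $\pi'/\Lambda$ acts smoothly, properly and cocompactly.

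By Lemma \ref{le:normal}, $\Lambda$ is a nonzero subgroup of $\ZZ^k$. Let $A$ be the direct summand of $\ZZ^k$ which contains $\Lambda$ with finite index. Then $A/\Lambda$ is a finite central subgroup of $\pi'/\Lambda$, so it acts trivially on $V$ by Lemma \ref{le:smith}. Thus $\pi'/A$ acts smoothly, properly and cocompactly on $V$. This group is torsion-free by Lemma \ref{le:quotient}, so the action is free. The quotient is a smooth closed aspherical manifold with fundamental group $\pi'/A$. This contradicts Lemma \ref{le:quotient}, and the theorem is proved.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Av} G. Avramidi, \emph{Periodic flats and group actions on locally symmetric spaces}, Geom. Topol. \textbf{17} (2013), 311--327.

\bibitem{Ba} G. Baumslag, \emph{Automorphism groups of residually finite groups}, J. London Math. Soc. \textbf{38} (1963), 117--118.

\bibitem{BV} J. M. Boardman and R. M. Vogt, \emph{Homotopy invariant algebraic structures on topological spaces}, Lecture Notes in Math. 347, Springer, 1973.

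\bibitem{Bre} G. E. Bredon, \emph{Introduction to compact transformation groups}, Academic Press, 1972.

\bibitem{Bro} K. S. Brown, \emph{Cohomology of groups}, Graduate Texts in Math. 87, Springer, 1982.

\bibitem{CWY} S. Cappell, S. Weinberger and M. Yan, \emph{Closed aspherical manifolds with center}, J. Topol. \textbf{6} (2013), 1009--1018.

\bibitem{Da} M. W. Davis, \emph{The geometry and topology of Coxeter groups}, Princeton University Press, 2008.

\bibitem{DH} M. W. Davis and J.-C. Hausmann, \emph{Aspherical manifolds without smooth or PL structure}, in: Algebraic topology (Arcata, 1986), Lecture Notes in Math. 1370, Springer, 1989, 135--142.

\bibitem{DV} E. Dyer and A. T. Vasquez, \emph{Some small aspherical spaces}, J. Austral. Math. Soc. \textbf{16} (1973), 332--352.

\bibitem{FW} B. Farb and S. Weinberger, \emph{Isometries, rigidity and universal covers}, Ann. of Math. (2) \textbf{168} (2008), 915--940.

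\bibitem{Go} D. H. Gottlieb, \emph{A certain subgroup of the fundamental group}, Amer. J. Math. \textbf{87} (1965), 840--856.

\bibitem{Hi} G. Higman, \emph{A finitely generated infinite simple group}, J. London Math. Soc. \textbf{26} (1951), 61--64.

\bibitem{KM} M. A. Kervaire and J. W. Milnor, \emph{Groups of homotopy spheres: I}, Ann. of Math. (2) \textbf{77} (1963), 504--537.

\bibitem{KS} R. C. Kirby and L. C. Siebenmann, \emph{Foundational essays on topological manifolds, smoothings, and triangulations}, Ann. of Math. Studies 88, Princeton University Press, 1977.

\bibitem{vL} W. van Limbeek, \emph{Symmetry gaps in Riemannian geometry and minimal orbifolds}, J. Differential Geom. \textbf{105} (2017), 487--517.

\bibitem{MM} I. Madsen and R. J. Milgram, \emph{The classifying spaces for surgery and cobordism of manifolds}, Ann. of Math. Studies 92, Princeton University Press, 1979.

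\bibitem{Mu} I. Mundet i Riera, \emph{Discrete degree of symmetry of manifolds}, Transform. Groups (2024).

\bibitem{Si} I. M. Singer, \emph{Infinitesimally homogeneous spaces}, Comm. Pure Appl. Math. \textbf{13} (1960), 685--697.

\bibitem{Sp} M. Spivak, \emph{Spaces satisfying Poincar\'e duality}, Topology \textbf{6} (1967), 77--101.

\bibitem{Wa} C. T. C. Wall, \emph{Classification problems in differential topology IV. Thickenings}, Topology \textbf{5} (1966), 73--94.

\end{thebibliography}

\end{document}
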